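\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bs}{\backslash}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\detp}{\operatorname{det}'}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
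\numberwithin{equation}{section}

\begin{document}
\title[Homology torsion and free Kleinian groups]{Homology torsion and Cheeger constants\\ of free Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
1) For odd $n\ge 5$ we bound the Cheeger constant of every complete hyperbolic $n$-manifold with free fundamental group from below by a positive constant depending only on~$n$. Hence the Hausdorff dimensions of the limit sets of Schottky groups, classical or not, stay away from $n-1$. This completes a theorem of Bowen, who treated even $n\ge 4$. 2) We prove a similar bound for the subgroups of cohomological dimension at most $(n-3)/2$ of a cocompact arithmetic lattice.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $\Gamma$ be a torsion-free discrete group of isometries of the hyperbolic space $\bbH^n$, and let $X=\Gamma\bs\bbH^n$. The \emph{Cheeger constant} $h(X)$ is the infimum of the ratio of boundary area to volume over the compact smooth domains in~$X$. Equivalently,
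\[
h(X)=\inf\bigl\{\norm{\nabla u}_1/\norm{u}_1 \bigm| 0\le u\in C_c^\infty(X),\ u\ne 0\bigr\}.
\]
It controls the bottom $\lambda_0(X)$ of the spectrum of the Laplacian and the critical exponent $\delta=\delta(\Gamma)$. Indeed, Cheeger's inequality and the Elstrodt--Patterson--Sullivan formula~\cite{sullivan-positivity} say that
\begin{equation}\label{eq: sullivan}
\lambda_0(X)\ge h(X)^2/4,\qquad \lambda_0(X)=\delta(n-1-\delta)\ \text{ if }\delta\ge (n-1)/2.
\end{equation}
For a convex cocompact group, $\delta$ is the Hausdorff dimension of the limit set~\cite{sullivan-density}. Lattices have $h=0$ and $\delta=n-1$. We are concerned with the following problem:
\begin{center}
Can a free group come arbitrarily close to these values?
\end{center}

It can if $n=2$ or $n=3$. There are free lattices in dimension~$2$. In dimension~$3$ one may take the commutator subgroup of the fiber group of a closed hyperbolic manifold that fibers over the circle. In the other direction, Phillips and Sarnak~\cite{phillips+sarnak} for $n\ge 4$, and Doyle~\cite{doyle} for $n=3$, found a uniform lower bound for $\lambda_0$ among \emph{classical} Schottky groups, which are defined by disjoint round balls. Their arguments rely on the shape of the fundamental domain. Whether there is a gap for all Schottky groups when $n\ge 4$ is a question of Bowen, recorded in Kapovich's survey~\cite{kapovich}.

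Bowen~\cite{bowen-cheeger} answered it for even $n\ge 4$, for all discrete free groups. His obstruction is the middle $\ell^2$-Betti number of a cocompact lattice. In odd dimensions all $\ell^2$-Betti numbers vanish, and to our knowledge the question has remained open there. We settle it by using the torsion in homology as the obstruction.

\subsection{Statement of results}
No finite generation or geometric finiteness is assumed in our main result.

\begin{theorem}\label{thm: free}
For every odd $n\ge 5$ there is $\epsilon(n)>0$ such that
\[ h(\Gamma\bs\bbH^n)\ge \epsilon(n) \]
for every discrete free subgroup $\Gamma<\Isom(\bbH^n)$.
\end{theorem}

\begin{corollary}\label{cor: gap}
For every $n\ge 4$ there is $\epsilon'(n)>0$ such that the following holds. If a torsion-free discrete group $\Gamma<\Isom(\bbH^n)$ has a free normal subgroup with amenable quotient, then
\[ \lambda_0(\Gamma\bs\bbH^n)\ge\epsilon'(n)\quad\text{and}\quad \delta(\Gamma)\le n-1-\epsilon'(n). \]
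In particular, the limit set of any Schottky group in $\Isom(\bbH^n)$ has Hausdorff dimension at most $n-1-\epsilon'(n)$.
\end{corollary}

\begin{proof}[Proof of corollary]
Regular coverings with amenable deck group preserve $\lambda_0$~\cite{bmp}. Now combine~\eqref{eq: sullivan} with Theorem~\ref{thm: free} if $n$ is odd, and with Bowen's theorem if $n$ is even.
\end{proof}

\begin{remark}
The corollary applies to groups isomorphic to surface groups. By the virtual fibering theorem~\cite{agol,wise} it also applies to groups isomorphic to subgroups of torsion-free lattices in $\Isom(\bbH^3)$.
\end{remark}

\begin{remark}[Other symmetric spaces]
Theorem~\ref{thm: free} supplies the last missing case of a classification: \emph{$\bbH^2$ and $\bbH^3$ are the only irreducible symmetric spaces of non-compact type whose quotients by discrete free groups can have arbitrarily small~$\lambda_0$.} The even-dimensional real hyperbolic spaces and the complex hyperbolic spaces of real dimension at least~$4$ are covered by~\cite{bowen-cheeger}, because their lattices have a non-zero $\ell^2$-Betti number in a degree $\ge 2$. The isometry groups of the remaining spaces have property~(T), which gives a uniform gap for all discrete subgroups of infinite covolume.
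\end{remark}

Within an arithmetic lattice we can replace freeness by a bound on the dimension.

\begin{theorem}\label{thm: arithmetic}
Let $n\ge 3$ be odd, and let $\Lambda<\Isom(\bbH^n)$ be a cocompact arithmetic lattice. There is $\epsilon(\Lambda)>0$ such that $h(\Gamma\bs\bbH^n)\ge\epsilon(\Lambda)$ for every subgroup $\Gamma<\Lambda$ of cohomological dimension at most $(n-3)/2$.
\end{theorem}

\begin{remark}
Fibered $3$-manifolds show that $(n-3)/2$ cannot be replaced by $(n-1)/2$ in general. We do not know whether Theorem~\ref{thm: arithmetic} extends to all discrete groups of cohomological dimension at most $(n-3)/2$. Our constants are not explicit.
\end{remark}

\subsection{On the proofs}
The guiding idea is taken from Sauer's work on volume and homology growth~\cite{sauer}. He uses asphericity and Poincar\'e duality to embed the homology of a large manifold into that of a complex with few cells. The determinant estimate of Gabber and Soul\'e~\cite{soule} then bounds the torsion by the number of these cells.

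We apply this to a finite subcomplex $K$ of $X$, and the small complex is its frontier~$L$. Write $|K|$ for the number of simplices. Suppose that $K$ is locally isomorphic to a fixed triangulated closed hyperbolic manifold~$M$, which carries one of the strongly acyclic coefficient systems of Bergeron and Venkatesh~\cite{bergeron+venkatesh}. Let $\tau(K)$ be the alternating sum of the logarithmic determinants of the boundary maps of~$K$ with these coefficients. The isoperimetric inequality $|L|\ge\epsilon|K|$ results from two estimates.
\begin{enumerate}
\item $|\tau(K)|\le C|L|$, because the homology of $K$ is a retract of that of~$L$.
\item $|\tau(K)|\ge c|K|-C|L|$, because $K$ resembles $M$, and $M$ has a lot of torsion.
\end{enumerate}
Both are proved in Section~\ref{sec: frontier}, after the choice of $M$ in Section~\ref{sec: comparison}.

A retraction alone is not enough, as one also exists in dimension~$3$. Besides torsion, $\tau(K)$ involves the covolumes of the homology lattices, and these depend on the norm of the retraction. The new point is that in our range of dimensions the retraction is \emph{canonical}, so it can be computed in two ways. Topological fillings show that it is integral, and fillings given by the spectral gap show that its norm is uniformly bounded. The same bound controls the small eigenvalues in step~(2).

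Theorem~\ref{thm: arithmetic} follows quickly in Section~\ref{sec: arithmetic}. For a general free group, $X$ does not cover~$M$. In Section~\ref{sec: free} we use an idea of Bowen~\cite{bowen-free} to immerse finite covers of arbitrarily large compact parts of $X$ into~$M$, and we show that this suffices.

\section{A closed manifold for comparison}\label{sec: comparison}

\subsection{The coefficient system}
Let $n\ge 3$ be odd. We fix a cocompact arithmetic lattice $\Lambda<\Isom(\bbH^n)$. Such lattices exist in every dimension, and any one will do for Theorem~\ref{thm: free}.

\begin{theorem}[Bergeron--Venkatesh]\label{thm: bv}
There are a closed oriented manifold $M_0=\Lambda_0\bs\bbH^n$ with $\Lambda_0$ commensurable to $\Lambda$, a tower $(M_i)$ of finite regular covers of $M_0$ whose systoles tend to infinity, and a local system $V$ of finitely generated free abelian groups on $M_0$ with these properties:
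\begin{enumerate}
\item $H_*(M_0;V\otimes\pi)=0$ for every unitary representation $\pi$ of $\Lambda_0$ on a Hilbert space. In particular, all groups $H_k(M_i;V)$ are finite.
\item The following limit exists and is non-zero:
\[ \lim_{i\to\infty}\frac{1}{\deg(M_i\to M_0)}\sum_k(-1)^k\log|H_k(M_i;V)|. \]
\end{enumerate}
\end{theorem}

Here $(M_i)$ is a tower of principal congruence covers. The module $V$ is a strongly acyclic arithmetic module as constructed in~\cite[Section~8.1]{bergeron+venkatesh}: no irreducible constituent of $V\otimes\bbC$ is isomorphic to its twist by the Cartan involution. The proof of~\cite[Lemma~4.1]{bergeron+venkatesh}, which refines~\cite[II.6.12]{borel+wallach}, bounds the $V$-twisted Hodge Laplacian away from zero uniformly over all irreducible unitary representations of the ambient Lie group. Applied to the representation induced from $\pi$, this gives~(1). Statement~(2) is the limit formula underlying~\cite[Theorem~1.4]{bergeron+venkatesh}. It combines Theorem~4.5 and Proposition~5.2 of that paper with M\"uller's theorem~\cite{mueller}.

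We fix a smooth triangulation of $M_0$. For each simplex we fix an orientation and a basis of $V$ over it. All this is pulled back to the covers $M_i$. Let $r$ be the rank of~$V$.

\begin{defn}
A \emph{manifold over $M_i$} is a triangulated $n$-manifold $X$ without boundary together with a continuous map $f\colon X\to M_i$. A vertex of $X$ is \emph{regular} if $f$ restricts to a simplicial isomorphism from its closed star onto the closed star of its image, a vertex of $M_i$.
\end{defn}

Chains on $X$ have coefficients in $f^*V$ (\emph{integral chains}) or in $f^*V\otimes\bbR$ (\emph{real chains}). They are finite unless we call them locally finite. A simplex with a regular vertex inherits an orientation and a basis from $M_0$. For the other simplices we choose these arbitrarily. We declare the resulting basis of the chain complex to be orthonormal. This defines a norm, the adjoint $\partial^*$, and the Laplacian $\Delta=\partial\partial^*+\partial^*\partial$.

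At regular vertices the row and column sums of the matrix of $\partial$ are bounded in terms of $M_0$ and $V$. So there is $\beta\ge 1$, depending only on these data, such that $\norm{\partial x},\norm{\partial^*x}\le\beta\norm{x}$ whenever all vertices in the support of $x$ are regular. Distances between vertices are measured in the $1$-skeleton.

\subsection{A local spectral gap}
The next lemma localizes the spectral gap by a sum of squares, a device used by Ozawa~\cite{ozawa} and by Bader and Nowak~\cite{bader+nowak}.

\begin{lemma}\label{lem: gap}
There are $\eta\in(0,1)$ and $d_0\ge 1$, depending only on $M_0$ and $V$, with the following property. If $x$ is a real chain in a manifold over $M_0$ and all vertices within distance $d_0$ of its support are regular, then
\[ \eta\norm{x}^2\le\langle\Delta x,x\rangle\le 2\beta^2\norm{x}^2. \]
\end{lemma}

\begin{proof}
The upper bound is clear. The chains of the universal cover of $M_0$ form a finite, free, based $\bbZ\Lambda_0$-complex. Its Laplacian in degree $k$ is a self-adjoint matrix $\Delta_k$ over $\bbZ\Lambda_0$. The Laplacian of an acyclic complex of Hilbert spaces is invertible. Hence Theorem~\ref{thm: bv}~(1), applied to the universal representation, yields $\eta\in(0,1)$ such that $\Delta_k\ge2\eta$ in every unitary representation and for every~$k$.

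A self-adjoint matrix over a complex group ring that is bounded below by a fixed positive constant in all unitary representations is a finite sum of hermitian squares. This is the archimedean Positivstellensatz~\cite{schmuedgen}; see also~\cite{bader+nowak}. Thus there are matrices $\xi_j$ over $\bbC\Lambda_0$ with
\begin{equation}\label{eq: squares}
\Delta_k-\eta=\sum\nolimits_j\xi_j^*\xi_j.
\end{equation}

A matrix unit times a group element amounts to two basis elements of $C_k(M_0;V)$ and a homotopy class of paths between the underlying simplices. Represent this class by an edge path in the barycentric subdivision. Lifting the path defines an operator on those chains of $X$ that are far from the non-regular vertices, and the reversed path gives the adjoint. The identity~\eqref{eq: squares} involves finitely many paths and finitely many homotopies between their concatenations. Choose $d_0$ so large that all of them lift, starting from any simplex in the support of~$x$. Then $\langle\Delta x,x\rangle-\eta\norm{x}^2=\sum_j\norm{\xi_jx}^2\ge0$.
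\end{proof}

Set $q:=1-\eta/(2\beta^2)\in(0,1)$. For an integer $T\ge1$ we define operators on real chains by
\[
E_T:=\Bigl(1-\frac{\Delta}{2\beta^2}\Bigr)^T,\qquad
G_T:=\frac{\partial^*}{2\beta^2}\sum_{j=0}^{T-1}\Bigl(1-\frac{\Delta}{2\beta^2}\Bigr)^j.
\]
As $\Delta$ commutes with $\partial$, we have
\begin{equation}\label{eq: parametrix}
\partial E_T=E_T\partial,\qquad \partial G_T+G_T\partial=1-E_T.
\end{equation}

\begin{lemma}\label{lem: parametrix}
If all vertices within distance $d_0+T$ of the support of $x$ are regular, then $\norm{E_Tx}\le q^T\norm{x}$ and $\norm{G_Tx}\le(\beta/\eta)\norm{x}$.
\end{lemma}

\begin{proof}
Consider the finite-dimensional space of chains supported within distance $T$ of the support of~$x$. By Lemma~\ref{lem: gap} the compression of $1-\Delta/(2\beta^2)$ to this space has norm at most~$q$. Since $\Delta$ enlarges supports by at most one step, $\norm{(1-\Delta/(2\beta^2))^jx}\le q^j\norm{x}$ for $j\le T$. Both estimates follow.
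\end{proof}

\subsection{The choice of $M$}\label{sub: choice}
By Theorem~\ref{thm: bv}~(2) there is $c>0$ such that, for all large~$i$,
\begin{equation}\label{eq: much torsion}
\Bigl|\sum\nolimits_k(-1)^k\log|H_k(M_i;V)|\Bigr|\ge c\,|M_i|.
\end{equation}
We put
\[ b:=\beta/\eta+1,\qquad b':=1+\beta b,\qquad \theta:=\min\{\eta,b^{-2}\},\qquad \varphi(t):=\log\max\{t,\theta\}. \]
Choose a real polynomial $p$ with
\begin{equation}\label{eq: polynomial}
|p(t)-\varphi(t)|\le \frac{c}{2nr}\quad\text{for }t\in[0,2\beta^2].
\end{equation}
None of these choices depends on $i$. We now fix $M:=M_i$, where $i$ is so large that~\eqref{eq: much torsion} holds and every edge loop of length at most $2\deg p$ in the barycentric subdivision of $M$ is null-homotopic. From here on, constants implied by $O(\cdot)$ depend only on the data fixed in this section.

\section{Bounds by the frontier}\label{sec: frontier}

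Let $X$ be a manifold over $M$, and let $K\subset X$ be a finite subcomplex. Its \emph{frontier} $L\subset K$ is the subcomplex of those simplices of $K$ that are faces of some simplex not in~$K$. For a locally finite chain $y$, we write $y|_K$ for the sum of its terms on simplices of~$K$.

\begin{defn}\label{def: fillable}
We call $K$ \emph{fillable} if its vertices are regular and if, for every $k\ge 0$, the following conditions hold with $\calC$ either the complex of finite chains or the complex of locally finite chains of $X$. The choice may depend on~$k$.
\begin{enumerate}
\item $H_k(\calC)=H_{k+1}(\calC)=0$, both for integral and for real chains.
\item Every real $k$-cycle $z$ of $K$ is the boundary of a real chain $y\in\calC$ with $\norm{y|_K}\le b\norm{z}$.
\end{enumerate}
\end{defn}

The goal of this section is the following inequality.

\begin{theorem}\label{thm: frontier}
There is $\epsilon_0>0$ such that $|L|\ge\epsilon_0|K|$ for every fillable subcomplex $K$ of a manifold over~$M$.
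\end{theorem}

\subsection{Determinants and lattices}
Let $Y\subset X$ be a finite subcomplex with regular vertices. We write $H_k(Y)$ and $H_k(Y)_\bbR$ for the homology of its integral and real chains. The latter carries the Euclidean quotient norm: the norm of a class is the least norm of a cycle representing it. The covolume of a discrete subgroup of a Euclidean space is taken in its linear span. Let $\reg_k(Y)$ be the covolume of the image of $H_k(Y)$ in $H_k(Y)_\bbR$.

We denote the product of the non-zero singular values of a linear map by $\detp$. With $\partial^Y$ and $\Delta^Y$ the boundary map and the Laplacian of $Y$ itself, we set
\begin{equation}\label{eq: tau}
\tau(Y):=\sum_k(-1)^k\log\detp\partial^Y_{k+1}=\frac12\sum_k(-1)^{k+1}k\log\detp\Delta^Y_k.
\end{equation}
The second equality holds because the non-zero eigenvalues of $\Delta_k^Y$ are the squares of the non-zero singular values of $\partial^Y_k$ and $\partial^Y_{k+1}$.

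The following facts are standard; compare~\cite[Section~2]{bergeron+venkatesh}. The bound on torsion is a form of the Gabber--Soul\'e estimate.

\begin{lemma}\label{lem: lattices}
Let $N:=r|Y|$. Then:
\begin{enumerate}
\item $\tau(Y)=\sum_k(-1)^k\bigl(\log|\tors H_k(Y)|-\log\reg_k(Y)\bigr)$.
\item $\detp\partial_k^Y\ge1$, $\ |\tors H_k(Y)|\le\beta^N$, and $\reg_k(Y)\le\beta^N$.
\item The image in $H_k(Y)_\bbR$ of any subgroup of $H_k(Y)$ has covolume at least $\beta^{-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_k\subset Z_k\subset C_k$ be the integral boundaries, cycles and chains of $Y$. Let $\bar B_k$ be the intersection of $C_k$ with the real span of $B_k$. Every subgroup of $C_k$ has covolume at least $1$, since its Gram determinant is a positive integer. The projection of $C_{k+1}$ to $Z_{k+1}^\perp$ is a lattice of covolume $1/\covol(Z_{k+1})$, which $\partial$ maps bijectively onto $B_k$. Therefore
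\[ \covol(B_k)\covol(Z_{k+1})=\detp\partial^Y_{k+1}\le\beta^N. \]
In particular, $\covol(B_k)$ and $\covol(Z_k)$ lie in $[1,\beta^N]$. Moreover,
\[
|\tors H_k(Y)|=\frac{\covol(B_k)}{\covol(\bar B_k)},\qquad \reg_k(Y)=\frac{\covol(Z_k)}{\covol(\bar B_k)}.
\]
Together with $\covol(Z_0)=1$ these formulas give (1) and (2). The image in (3) equals $A/\bar B_k$ for a subgroup $\bar B_k\subset A\subset Z_k$. Its covolume is $\covol(A)/\covol(\bar B_k)\ge\beta^{-N}$.
\end{proof}

\subsection{The retraction and the upper estimate}
In this subsection and the next, $K$ is fillable, $\iota\colon L\to K$ is the inclusion of its frontier, and $N:=r|L|$.

\begin{lemma}\label{lem: retraction}
For every $k$ there is a homomorphism $s\colon H_k(K)\to H_k(L)$ with $\iota_*\circ s=\id$ whose real linear extension has norm at most $b'$. For a real cycle $z$ of $K$ and any real $y\in\calC$ with $\partial y=z$, it is given by
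\begin{equation}\label{eq: section}
s[z]=\bigl[z-\partial(y|_K)\bigr].
\end{equation}
\end{lemma}

\begin{proof}
We first show that~\eqref{eq: section} defines a homomorphism, both for integral and for real chains. A filling $y$ exists because $H_k(\calC)=0$. The cycle $z-\partial(y|_K)$ lies in $K$. As it equals $\partial(y-y|_K)$, it lies in~$L$.

Since $H_{k+1}(\calC)=0$, any other filling has the form $y+\partial w$ with $w\in\calC$. We have
\[ (\partial w)|_K=\partial(w|_K)+w',\quad\text{where } w':=\bigl(\partial(w-w|_K)\bigr)\big|_K \]
is a chain in $L$. So the cycle in~\eqref{eq: section} changes by $-\partial w'$, and its class is independent of~$y$. If $z$ bounds in $K$, we may take $y$ in $K$ and obtain zero. Thus $s$ is well defined and additive, and evidently $\iota_*\circ s=\id$.

An integral filling is also a real filling. Hence the real version of $s$ is the linear extension of the integral one. Computing it with the filling from Definition~\ref{def: fillable}~(2) gives $\norm{s}\le1+\beta b=b'$.
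\end{proof}

\begin{lemma}\label{lem: upper}
We have $\dim H_k(K)_\bbR\le N$ for every $k$, and $\tau(K)=O(|L|)$.
\end{lemma}

\begin{proof}
The injectivity of $s$ gives the bound on the dimension. With Lemma~\ref{lem: lattices}~(2) it also gives $|\tors H_k(K)|\le\beta^N$. Applying Lemma~\ref{lem: lattices}~(3) to the subgroup $s(H_k(K))$ of $H_k(L)$, we find
\[ \beta^{-N}\le (b')^N\reg_k(K). \]
On the other hand, $\iota_*$ has norm at most $1$, and it maps the lattice $H_k(L)/\tors$ onto $H_k(K)/\tors$. If $A$ is the kernel of this map of lattices, then
\[ \reg_k(K)\le \reg_k(L)/\covol(A)\le\beta^{2N}. \]
The claim now follows from Lemma~\ref{lem: lattices}~(1).
\end{proof}

\subsection{The lower estimate}
For a function $\psi$ on $[0,2\beta^2]$ let
\[ \tau_\psi(Y):=\frac12\sum\nolimits_k(-1)^{k+1}k\,\tr\psi(\Delta_k^Y). \]

\begin{lemma}\label{lem: small eigenvalues}
$\tau(K)=\tau_\varphi(K)+O(|L|)$.
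\end{lemma}

\begin{proof}
Fix $k$. Let $Q_K$ and $Q_L$ be the linear maps that send a real $k$-boundary of $K$, respectively $L$, to its filling of least norm in that complex. Their singular values are the reciprocals of the non-zero singular values of $\partial^K_{k+1}$ and $\partial^L_{k+1}$.

Consider the pairs $(z,y|_K)$, where $z$ is a real $k$-boundary of $K$ and $y\in\calC$ fills~$z$. They form a finite-dimensional vector space. Selecting for each $z$ the second component of least norm defines a linear map $S$ with $\norm{S}\le b$. By~\eqref{eq: section}, the cycle $z-\partial Sz$ bounds in $L$. Hence
\[ Sz+Q_L(z-\partial Sz) \]
fills $z$ in $K$, and $Q_Kz$ is its orthogonal projection to $(\ker\partial^K_{k+1})^\perp$. For the singular values, in decreasing order and extended by zero, this implies
\[ \sigma_j(Q_K)\le b+b'\sigma_j(Q_L). \]
Let $m\le N$ be the rank of $Q_L$. At most $m$ singular values of $Q_K$ exceed $b$. Since $b\ge1$ and $\sigma_j(Q_L)\ge1/\beta$ for $j\le m$, their product is at most
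\[ \prod_{j\le m}\bigl(b+b'\sigma_j(Q_L)\bigr)\le\frac{(b\beta+b')^N}{\detp\partial^L_{k+1}}\le(b\beta+b')^N. \]
This holds for every $k$, and $\theta\le b^{-2}$. So the sum of $|\log t|$ over the eigenvalues $t\in(0,\theta)$ of $\Delta^K$ is $O(|L|)$. For these eigenvalues $|\varphi(t)-\log t|\le|\log t|$. The eigenvalue $0$ has multiplicity $O(|L|)$ by Lemma~\ref{lem: upper}. On all remaining eigenvalues $\varphi$ agrees with $\log$. Now use~\eqref{eq: tau}.
\end{proof}

\begin{lemma}\label{lem: local}
$\tau_p(K)=\dfrac{|K|}{|M|}\,\tau_p(M)+O(|L|)$.
\end{lemma}

\begin{proof}
A vertex of $K$ outside $L$ is regular, and its whole star lies in $K$. Thus paths and homotopies in $M$ lift uniquely to $K$ as long as they stay away from~$L$.

Expand $p(\Delta^M)$ in $\partial$ and $\partial^*$. Its diagonal block at a simplex is a sum over edge loops of length at most $2\deg p$ in the barycentric subdivision, and likewise for~$K$. There are finitely many such loops in $M$, and all are null-homotopic. Fix a null-homotopy for each of them. If a simplex $e$ of $K$ is farther from $L$ than some constant, these null-homotopies lift at~$e$. The loops at $e$ then correspond bijectively to the loops at $f(e)$, and the diagonal blocks of $p(\Delta^K)$ at $e$ and of $p(\Delta^M)$ at $f(e)$ coincide. There are $O(|L|)$ other simplices, and their blocks are bounded.

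It remains to count lifts. If $e'$ is a face of a simplex $e$ of $M$, then passing to the face maps the lifts of $e$ in $K$ injectively to the lifts of $e'$ in $K$. The image contains all lifts outside~$L$. So the two numbers of lifts differ by at most $|L|$. As $M$ is connected, every simplex of $M$ has $|K|/|M|+O(|L|)$ lifts in~$K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: frontier}]
By Lemma~\ref{lem: gap} the spectrum of $\Delta^M$ lies in $[\eta,2\beta^2]$, so $\tau_\varphi(M)=\tau(M)$. By Lemma~\ref{lem: lattices}~(1) and~\eqref{eq: much torsion}, $|\tau(M)|\ge c|M|$. Further,~\eqref{eq: polynomial} gives $|\tau_\varphi(Y)-\tau_p(Y)|\le c|Y|/4$ for $Y=K$ and $Y=M$. Lemmas~\ref{lem: small eigenvalues} and~\ref{lem: local} therefore yield
\[ |\tau(K)|\ge\frac c2\,|K|-O(|L|). \]
Comparing this with Lemma~\ref{lem: upper}, we obtain $|K|=O(|L|)$.
\end{proof}

\subsection{From subcomplexes to functions}
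We say that a smooth map is \emph{$2$-controlled} on a set if there its derivative changes the length of each tangent vector by a factor between $1/2$ and~$2$.

\begin{corollary}\label{cor: functions}
There is $\epsilon_1>0$ with the following property. Let $f\colon X\to M$ be a smooth map that makes a smoothly triangulated Riemannian manifold $X$ a manifold over~$M$. Let $0\le u\in C_c^\infty(X)$. Suppose that every union of closed $n$-simplices meeting $\supp u$ is fillable, and that $f$ is $2$-controlled on the closed stars of their vertices. Then $\norm{\nabla u}_1\ge\epsilon_1\norm{u}_1$.
\end{corollary}

\begin{proof}
Let $\bar u(e)$ be the mean of $u$ on an $n$-simplex $e$. The stars in question are uniformly bi-Lipschitz to the finitely many stars of~$M$. Comparison of volumes and the $L^1$-Poincar\'e inequality on these stars give a constant $C=C(M)$ with
\[ \norm{u}_1\le C\sum_e\bar u(e),\qquad \sum_{e\cap e'\ne\emptyset}|\bar u(e)-\bar u(e')|\le C\norm{\nabla u}_1. \]
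For $t>0$ let $K_t$ be the union of the $n$-simplices with $\bar u>t$, and let $L_t$ be its frontier. Every simplex of $L_t$ is a common face of $n$-simplices $e,e'$ with $\bar u(e)>t\ge\bar u(e')$. Theorem~\ref{thm: frontier} now implies
\[
\frac{\epsilon_0}{C}\norm{u}_1\le\epsilon_0\int_0^\infty|K_t|\,dt\le\int_0^\infty|L_t|\,dt\le2^{n+1}C\norm{\nabla u}_1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm: arithmetic}}\label{sec: arithmetic}

Let $d:=(n-3)/2$, and let $\Gamma<\Lambda$ have cohomological dimension at most~$d$. Pulling back test functions shows that the Cheeger constant does not increase under passage to a finite cover. So we may replace $\Gamma$ by its intersection with $\pi_1(M)$. Then $X=\Gamma\bs\bbH^n$ covers $M$, and all vertices of the lifted triangulation are regular. By Corollary~\ref{cor: functions} it suffices to prove that every finite subcomplex $K$ is fillable. Let $z$ be a real $k$-cycle of~$K$.

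If $k\ge d+1$, we use finite chains. Condition~(1) of Definition~\ref{def: fillable} holds because $X$ is aspherical. Choose a finite chain $y_0$ with $\partial y_0=z$. By~\eqref{eq: parametrix}, the chain $y=G_Tz+E_Ty_0$ also fills~$z$. By Lemma~\ref{lem: parametrix} it satisfies $\norm{y}\le b\norm{z}$ for large $T$, where we take $y_0=0$ if $z=0$.

If $k\le d$, we use locally finite chains. By Poincar\'e duality their homology in degree $j$ is the cohomology of $\Gamma$ in degree $n-j$. It vanishes for $j\le d+1$, since then $n-j>d$. By Lemma~\ref{lem: parametrix} and its proof, the chains $G_Tz$ converge in $\ell^2$ to a locally finite chain $y$ with $\partial y=z$ and $\norm{y}\le b\norm{z}$. \qed

\section{Proof of Theorem~\ref{thm: free}}\label{sec: free}

\subsection{Setup}
Let $n\ge5$ be odd, let $\Gamma$ be a discrete free group of isometries, and let $X=\Gamma\bs\bbH^n$. Given $0\le u\in C_c^\infty(X)$, we will show that
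\begin{equation}\label{eq: goal}
\norm{\nabla u}_1\ge\epsilon_1\norm{u}_1
\end{equation}
with $\epsilon_1$ as in Corollary~\ref{cor: functions}. We make two reductions.
\begin{enumerate}
\item The support of $u$ lies in a compact connected submanifold. This lifts to the cover of $X$ that corresponds to the image of its fundamental group. So we may assume that $\Gamma$ has a finite free basis~$\Sigma$.
\item After passing to a double cover, we may assume that $\Gamma$ lies in the group $G$ of orientation-preserving isometries.
\end{enumerate}
We write $M=\Lambda_M\bs\bbH^n$ with $\Lambda_M<G$. Let $\ell$ be twice the maximal Riemannian length of a straight segment in a simplex of~$M$.

\subsection{Mapping finite covers to $M$}

\begin{defn}
Let $D\subset X$ be compact. A \emph{$D$-model} consists of a finite, possibly disconnected, cover $\pr\colon X'\to X$, a smooth map $f\colon X'\to M$, and a smooth triangulation of $X'$ with the following property: every vertex of a simplex meeting $\pr^{-1}(D)$ is regular, and $f$ is $2$-controlled on its closed star.
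\end{defn}

The simplices in these stars have diameter at most $\ell$. The next lemma is a variant of Bowen's perturbation theorem~\cite{bowen-free}, and the first paragraph of the proof is his argument.

\begin{lemma}\label{lem: models}
For every compact $D\subset X$ there is a $D$-model.
\end{lemma}

\begin{proof}
Let $O$ be a neighborhood of the identity in $G$, and let $\mu$ be the invariant probability measure on the compact space $G/\Lambda_M$. Choose a finite Borel partition $(Y_a)$ of $G/\Lambda_M$ which is so fine that, for every $\sigma\in\Sigma$,
\[ \sigma Y_a\cap Y_{a'}\ne\emptyset\ \Longrightarrow\ y'\in O\sigma y\ \text{ for all }y\in Y_a,\ y'\in Y_{a'}. \]
The numbers $w(a)=\mu(Y_a)$ and $w_\sigma(a,a')=\mu(\sigma Y_a\cap Y_{a'})$ satisfy
\[ \sum\nolimits_{a'}w_\sigma(a,a')=w(a)=\sum\nolimits_{a'}w_\sigma(a',a). \]
This is a homogeneous linear system over $\bbZ$. Hence it has a solution in non-negative integers with the same vanishing entries, which we again denote by $w,w_\sigma$. Let $\Omega$ be a finite set with $w(a)$ elements of type $a$ for each~$a$. Let $\sigma$ act by a permutation that sends exactly $w_\sigma(a,a')$ elements of type $a$ to elements of type~$a'$. Since $\Gamma$ is free, this defines an action of $\Gamma$ on $\Omega$. For $\omega$ of type $a$ choose $g_\omega\in G$ with $g_\omega\Lambda_M\in Y_a$. By construction there are $\alpha(\sigma,\omega)\in\Lambda_M$ with
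\[ g_{\sigma\omega}\,\alpha(\sigma,\omega)\,g_\omega^{-1}\in O\sigma. \]
Using freeness once more, we extend $\alpha$ to a cocycle $\Gamma\times\Omega\to\Lambda_M$. Then
\[ \rho(\gamma,\omega):=g_{\gamma\omega}\,\alpha(\gamma,\omega)\,g_\omega^{-1} \]
satisfies $\rho(\gamma\gamma',\omega)=\rho(\gamma,\gamma'\omega)\rho(\gamma',\omega)$. For each fixed $\gamma$ it tends to $\gamma$, uniformly in $\omega$, as $O$ shrinks.

Choose a smooth function $\chi\ge0$ on $\bbH^n$, independently of $O$, whose $\Gamma$-translates form a locally finite partition of unity. In the hyperboloid model, let $\Phi(x,\omega)\in\bbH^n$ be the normalization of the future-directed timelike vector
\[ \sum\nolimits_{\gamma\in\Gamma}\chi(\gamma x)\,\rho(\gamma,\omega)^{-1}\gamma x. \]
The cocycle identity gives $\Phi(\gamma x,\gamma\omega)=\rho(\gamma,\omega)\Phi(x,\omega)$. So $(x,\omega)\mapsto g_\omega^{-1}\Phi(x,\omega)$ descends to a smooth map
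\[ f\colon X':=\Gamma\bs(\bbH^n\times\Omega)\longrightarrow M. \]
As $O$ shrinks, $\Phi(\cdot,\omega)$ tends to the identity in $C^1$ on compact sets, uniformly in~$\omega$. We may thus assume that $f$ is $2$-controlled over the $10\ell$-neighborhood of~$D$.

Through a point $x$ over the $5\ell$-neighborhood of $D$ we can lift every simplex of $M$ that contains $f(x)$, by lifting straight segments. These lifts form a finite, smoothly embedded simplicial complex. Its interior contains the preimage of the closed $3\ell$-neighborhood of~$D$. The subcomplex generated by the simplices that meet this preimage extends to a smooth triangulation of~$X'$~\cite[10.7]{munkres}. This is the required model.
\end{proof}

\subsection{Fillings that are uniform in the model}
The constant in the next lemma depends on $X$. What matters is that it does not depend on the model.

\begin{lemma}\label{lem: a priori}
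There are a compact set $D_1\subset X$, containing the $2\ell$-neighborhood of $\supp u$, and a constant $A$ such that the following holds in every $D_1$-model. Let $K$ be a union of closed $n$-simplices that meet $\pr^{-1}(\supp u)$.
\begin{enumerate}
\item If $k\ge2$, every real $k$-cycle $z$ of $K$ bounds a finite chain $y$ over $D_1$ with $\norm{y}\le A\norm{z}$.
\item If $k\le1$, every finite real $k$-cycle $z$ of $X'$ bounds a locally finite chain $y$ with $\norm{y|_K}\le A\norm{z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $X$ is homotopy equivalent to a wedge of circles. Choose the equivalence from the wedge to $X$ to be smooth on each circle and constant near the vertex. Choose its homotopy inverse to be smooth away from the preimage of a smaller neighborhood of the vertex. The composite is a smooth self-map of $X$ whose derivative has rank at most~$1$. Fix a smooth homotopy $P\colon X\times[0,1]\to X$ from the identity to this map.

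Let $D_0$ be the closed $2\ell$-neighborhood of $\supp u$, and let $D_1$ be the closed $10\ell$-neighborhood of $P(D_0\times[0,1])$. In a $D_1$-model, $P$ lifts to a homotopy $P'$ of $X'$ that starts at the identity.

Let $\calZ$ be either the triangulation of $X'$ or its dual cell decomposition. We consider cochains of $\calZ$ and differential forms, both with arbitrary support, with coefficients in $f^*V\otimes\bbR$ or its dual. Pulling back by $P'$ and integrating over $[0,1]$, with parallel transport of the coefficients, gives an operator $J$ on forms. With the appropriate sign,
\[ dJ+Jd=\id\quad\text{in degrees}\ \ge2, \]
because the end map of $P'$ annihilates forms of these degrees.

Let $I$ be the integration map from forms to cochains of $\calZ$. It has a right inverse $W$ which is a cochain map and sends a cochain supported on one cell to a smooth form supported in the open star of that cell. To construct $W$, use acyclic carriers to choose a chain map from the barycentric subdivision to $\calZ$ that is carried by closed cells and is left inverse to subdivision. Compose its transpose with the Whitney map of a smooth partition of unity subordinate to the open stars of the subdivision~\cite[Section~6.2]{singer+thorpe}. These choices are local. We make them once on $M$, pull them back over $D_1$, and extend them arbitrarily over the rest of~$X'$. Then $F:=IJW$ satisfies
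\begin{equation}\label{eq: contraction}
dF+Fd=\id\quad\text{on cochains of degree}\ \ge2.
\end{equation}

Let $e$ be a cell of $\calZ$ over $D_0$. The matrix block of $F$ in row $e$ and column $e'$ is obtained by integrating the forms attached to $e'$ over $P'(e\times[0,1])$. It vanishes unless the star of $e'$ meets this set. In that case $e'$ lies over $D_1$, within a distance of $e$ that is bounded in terms of $\ell$ and the derivative of $P$ on $D_0\times[0,1]$.

The blocks are bounded in terms of the same derivative, $M$ and $V$. Indeed, $f$ is $2$-controlled over $D_1$, so the volumes of the cells, the Whitney forms, and the parallel transport along paths of bounded length are all bounded there. Moreover, the $n$-simplices over $D_1$ have volume bounded below, and a ball in $X'$ has no more volume than a ball of the same radius in $\bbH^n$. Consider the matrix formed by the rows of $F$ over $D_0$. We have shown that it has boundedly many non-zero blocks in each row and each column, all of bounded size. Its operator norm is therefore at most a constant $A$ independent of the model.

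For (1), take $\calZ$ to be the triangulation, with the dual coefficients. Each row of $F$ is finite, so its transpose acts on finite chains. By~\eqref{eq: contraction} the transpose maps $z$ to the required filling.

For (2), take $\calZ$ to be the dual decomposition. As $X'$ is oriented, its cochains of degree $n-k$ are the locally finite $k$-chains of the triangulation. The cells dual to simplices of $K$ lie over $D_0$. Since $n-k\ge2$, the chain $y=\pm Fz$ has the stated properties.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm: free}}
Take $D_1$ and $A$ from Lemma~\ref{lem: a priori}. Choose $T$ with $Aq^T\le1$, and let $D$ be the closed $(d_0+T+1)\ell$-neighborhood of $D_1$. Only now do we choose a $D$-model, using Lemma~\ref{lem: models}. It is also a $D_1$-model. All vertices within distance $d_0+T$ of a simplex over $D_1$ are regular, so Lemma~\ref{lem: parametrix} applies to every chain over~$D_1$.

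Let $K$ be a union of closed $n$-simplices meeting the support of $u\circ\pr$. We claim that $K$ is fillable. Let $z$ be a real $k$-cycle of~$K$.

For $k\ge2$ we use finite chains. Their homology vanishes in degrees $k$ and $k+1$, since $X'$ is homotopy equivalent to a graph. Let $y_0$ be the filling of $z$ from Lemma~\ref{lem: a priori}~(1), and set $y:=G_Tz+E_Ty_0$. Then $\partial y=z$ by~\eqref{eq: parametrix}, and
\[ \norm{y}\le(\beta/\eta+q^TA)\norm{z}\le b\norm{z}. \]

For $k\le1$ we use locally finite chains. By Poincar\'e duality their homology in degrees $k$ and $k+1$ is cohomology of $X'$ in degrees at least $n-2$. It vanishes because $n-2\ge2$; this is the step that fails for $n=3$. Let $y_1$ be the filling of the finite cycle $E_Tz$ from Lemma~\ref{lem: a priori}~(2), and set $y:=G_Tz+y_1$. Again $\partial y=z$, and
\[ \norm{y|_K}\le(\beta/\eta+Aq^T)\norm{z}\le b\norm{z}. \]

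So $K$ is fillable, and Corollary~\ref{cor: functions} applies to $u\circ\pr$. Dividing the resulting inequality by the degree of $\pr$ gives~\eqref{eq: goal}. The constant $\epsilon_1$ depends only on the choices made in Section~\ref{sec: comparison}, which can be fixed once for each~$n$. Theorem~\ref{thm: free} follows with $\epsilon(n)=\epsilon_1$. \qed

\end{document}
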